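\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bu}{{\mathbf u}}
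\newcommand{\bv}{{\mathbf v}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\X}{\mathsf X}
\newcommand{\ol}{\overline}
\newcommand{\dd}{\,d}
\newcommand{\eps}{\varepsilon}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Critical Liouville quantum gravity as a mating \\ of the two trees of flat JT gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that flat Jackiw--Teitelboim (JT) gravity and critical ($\gamma=2$) Liouville quantum gravity (LQG) with an independent Gaussian free field are two descriptions of one random object. If the endpoints of every horizontal and every vertical chord of a flat JT disk are identified, its boundary becomes a critical LQG disk. Euclidean lengths become quantum lengths of level lines, turning numbers become heights of the field, and the quantum boundary length of JT gravity becomes LQG area. Each side almost surely determines the other. This establishes a correspondence suggested by Budd.

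The result is also a mating-of-trees theorem at $\gamma=2$. It comes with a continuous space-filling version of $\SLE_4$ and with an encoding that determines the surface. Both are lost in the $\gamma\uparrow2$ limit of the theory of Duplantier, Miller and Sheffield. The proof shows that the two surfaces are built from the same tree of Cauchy excursions.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec-intro}

A \emph{flat JT disk} with base length $b$ is the upper half-disk $\D_+$ with the random flat metric $|F'(z)|^2|dz|^2$, where
\begin{equation}\label{eq-jt}
F'(z)=C\,\frac{e^{G(z)}}{\sqrt{1-z^2}},\qquad G(z)=\sum_{n\ge1}\frac{G_n}{\sqrt n}z^n,\qquad G_n\overset{\mathrm{i.i.d.}}\sim N(0,1).
\end{equation}
The constant $C>0$ and the primitive $F$ are chosen so that $F$ maps the \emph{base} $[-1,1]$ onto $[0,b]$. The semicircle is called the \emph{rough boundary}, and the law of the surface is denoted by $\P_b$. Ferrari \cite{ferrari-jt,ferrari-lattice} derived metrics of this type from the path integral of Jackiw--Teitelboim gravity, and Ang \cite{ang} proved that $\P_b$ is the scaling limit of random rectilinear disks.

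The older model of two-dimensional quantum gravity is \emph{Liouville quantum gravity} (LQG), which has a parameter $\gamma\in(0,2]$ and is nowhere flat. For $\gamma<2$, its central structure theorem is the \emph{mating of trees} of Duplantier, Miller and Sheffield \cite{dms}. It says that an LQG surface is obtained by gluing two random trees, that the interface between them is a space-filling Schramm--Loewner evolution (SLE), and that the trees determine the surface. This picture degenerates at the critical value $\gamma=2$. Aru, Holden, Powell and Sun \cite{ahps} showed that as $\gamma\uparrow2$ the two trees collapse into one, the curve degenerates, and the limiting encoding does not determine the surface.

We show that critical LQG is nevertheless a mating of two trees, and that flat JT gravity supplies them. The horizontal chords of a flat disk do not cross each other, so one can think of them as the points of a tree, and likewise for the vertical chords. Theorem~\ref{thm-main} says that gluing these two trees along the boundary of a flat JT disk gives critical LQG together with an independent Gaussian free field (GFF), with no loss of information. A relation between the two theories was suggested by Budd \cite{budd} on the basis of a bijection between discrete models; see also \cite[Section~1.3]{ang}.

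\subsection{The two surfaces and their mating}\label{subsec-mating}

Let $\cS\sim\P_b$. Directions on $\cS$ are read through $F$. A \emph{chord} is the closure of a maximal horizontal or vertical segment in the interior of $\cS$; we also count the base as a chord. For $p,q\in\partial\cS$, write $p\sim q$ if there is a finite sequence $p=p_0,\dots,p_k=q$ in which consecutive points are the endpoints of a chord.

Send a vertical ray into $\cS$ from each point of the base, and remove the closure of the region covered. The remaining components are the \emph{pockets} of the first generation. We will see that each is cut off by a vertical chord. Take this chord as a new base, send perpendicular rays into the pocket, and iterate. The rays turn left or right by a right angle on entering a pocket. The \emph{turning number} of a pocket is the number of left turns minus the number of right turns made to enter it. Finally, Ferrari's \emph{quantum boundary length} is the critical Gaussian multiplicative chaos
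\begin{equation}\label{eq-m}
\fm=\lim_{\eps\downarrow0}\sqrt{\log(1/\eps)}\;\eps\,\bigl|F'((1-\eps)e^{i\theta})\bigr|^2\dd\theta,\qquad 0<\theta<\pi .
\end{equation}

On the other side, let $\Q_b$ be the law of the critical LQG disk $\cD=(\D,\phi,1)$ with boundary length $b$ and one marked boundary point, its \emph{root} \cite{ahps,ag}. Let $\mu_\phi$ be its area measure. Let $h$ be an independent zero-boundary GFF with height gap $2\lambda$, and consider $(\cD,h)$ up to conformal changes of coordinates. The zero level lines of $h$ between boundary points form a closed set $A\supset\partial\D$, the two-valued set $\mathbb A_{-\lambda,\lambda}$ of \cite{asw}. We call the components of $\D\setminus A$ the \emph{loops} of the first generation. Each is a Jordan domain touching $\partial\D$, in which $h$ is $\pm\lambda$ plus a new zero-boundary GFF. Iterating gives loops of all generations, each with a \emph{height} in $\lambda\mathbb Z$.

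\begin{theorem}\label{thm-main}
There is a constant $c\in(0,\infty)$ such that the following holds for every $b>0$. One can couple $\cS\sim\P_b$ with $(\cD,h)$ as above so that almost surely there is a continuous surjection $\Pi:\partial\cS\to\ol\D$ with these properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Pi(p)=\Pi(q)$ if and only if $p\sim q$. In particular, $\partial\cS/\!\sim$ is homeomorphic to $\ol\D$.
\item $\Pi$ maps the base onto $\partial\D$, taking Euclidean length to quantum length. It maps the rough boundary of each pocket onto the closure of a loop, and this gives a bijection between pockets and loops of each generation. A pocket with base length $\ell$ and turning number $\tau$ corresponds to a loop with quantum boundary length $\ell$ and height $\lambda\tau$.
\item $\Pi_*\fm=c\,\mu_\phi$.
\end{enumerate}
Moreover, each of $\cS$ and $(\cD,h)$ is almost surely a measurable function of the other.
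\end{theorem}

The proof also gives the exact law of the quantum boundary length.

\begin{corollary}\label{cor-length}
Under $\P_b$, the total mass of $\fm$ has the law of $c'b^2/E$, where $E$ is a standard exponential variable and $c'\in(0,\infty)$ is a constant.
\end{corollary}

\subsection{Space-filling \texorpdfstring{$\SLE_4$}{SLE4} and the Cauchy cascade}\label{subsec-cascade}

The image of the rough boundary is a space-filling curve, which can be defined from $h$ alone. Traverse $\partial\D$ counterclockwise from the root. The \emph{root} of a first-generation loop is the first of its boundary points that we meet if its height is $\lambda$, and the last if its height is $-\lambda$. Orient these loops clockwise. Apply the same rule inside each loop, using its root, its orientation and the increments of the height, so that the orientation alternates between generations. Let $\omega_1$ be the traversal of $\partial\D$. To obtain $\omega_{n+1}$ from $\omega_n$, insert a traversal of each loop of generation $n$ at the moment when the traversal of its parent reaches its root.

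\begin{theorem}\label{thm-curve}
Almost surely the curves $\omega_n$ converge uniformly, modulo reparametrization, to a continuous curve $\omega$ whose range is $\ol\D$.
\end{theorem}

We call $\omega$ \emph{space-filling $\SLE_4$}. Its law is conformally invariant. In Theorem~\ref{thm-main} it is the restriction of $\Pi$ to the rough boundary, and as an unparametrized curve it is independent of $\phi$.

The link between the two surfaces is the following object. A \emph{Cauchy excursion} of duration $b$ is the bridge of duration $b$ of a standard symmetric Cauchy process, cyclically shifted to start at its minimum. We index by finite words $\bu$ of positive integers.

\begin{definition}\label{def-cascade}
A \emph{Cauchy cascade} started from $b$ is a family $(T_\bu)$ constructed as follows. Set $b_\emptyset=b$. Given the earlier generations, the paths $T_\bu$ with $|\bu|=n$ are independent Cauchy excursions of durations $b_\bu$. The $i$th largest jump of $T_\bu$ has absolute size $b_{\bu i}$, sign $\eps_{\bu i}$ and location $x_{\bu i}$.
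\end{definition}

For $0<x<b$, let $T_\emptyset(x)$ be the quantum length of the level line of $h$ from the root to the boundary point at quantum distance $x$. Define the same function in every loop. Rank the loops inside each parent by quantum boundary length, so that they are indexed by words.

\begin{theorem}\label{thm-encoding}
These functions have c\`adl\`ag versions which form a Cauchy cascade started from $b$. The cascade almost surely determines $(\cD,h)$.
\end{theorem}

Theorem~\ref{thm-main} and Corollary~\ref{cor-length} use results of \cite{ang}, listed in Section~\ref{subsec-inputs}. Those results rest on two statements that \cite{ang} quotes from a companion paper, which was not public when \cite{ang} was posted; we do not reprove them. Theorems~\ref{thm-curve} and~\ref{thm-encoding} do not depend on these two statements.

\medskip
\noindent\textbf{Proof strategy.}
We decompose both surfaces according to a Cauchy cascade, and couple them by using the same cascade.

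\smallskip
\noindent\emph{Finding the cascade.}
In a JT disk, the region covered by the rays is the region under the graph of a Cauchy excursion, and the pockets sit on its jumps (Proposition~\ref{prop-jt}). On the LQG disk, a critical welding identity (Proposition~\ref{prop-weld}) shows that $T_\emptyset$ is also a Cauchy excursion. Its jumps are the loops, and $A$ is obtained from its graph by gluing along horizontal segments (Proposition~\ref{prop-quotient}).

\smallskip
\noindent\emph{Passing to infinite depth.}
In any bounded simply connected domain, the expected sum of the squared diameters of the loops is at most a universal constant times the area (Proposition~\ref{prop-diam}). This estimate makes the nested loops shrink uniformly, which gives the curve. With the Efron--Stein inequality, it also shows that the cascade determines the conformal structure. The two measures are identified through a fixed-point equation on the cascade.

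\subsection{Related work}\label{subsec-related}

\noindent\textbf{Flat JT gravity and Budd's bijection.}
Budd \cite{budd} draws an integer-labeled quadrangulation on the double of a rectilinear disk, using vertical segments on one face and horizontal segments on the other. Turning numbers become labels. Theorem~\ref{thm-main} has the same shape, although we do not prove that the discrete bijection converges to it. Ang \cite{ang} observed that a branching exploration of the JT disk is governed by the growth-fragmentation of \cite{ads}, which also appears in \cite{ahps}. This matches certain lengths in law. Theorem~\ref{thm-main} identifies the surfaces themselves. Work of Budd and Curien on flat disks as metric spaces is announced in \cite{ang}.

\medskip
\noindent\textbf{Critical LQG.}
Holden and Powell \cite{hp} obtained the critical quantum zipper as a limit of the subcritical one, and we use their strategy in Appendix~\ref{app-weld}. Critical disks cut by $\CLE_4$ and its explorations are studied in \cite{ahps,ag,kammerer}. Subcritical explorations whose lengths are stable processes appear in \cite{msw-lqg}. The idea of proving measurability by Efron--Stein comes from \cite{dms}. It requires the removability of $\SLE_4$, due to Kavvadias, Miller and Schoug \cite{kms}.

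\medskip
\noindent\textbf{Level lines and space-filling curves.}
Level lines of the GFF were constructed in \cite{ss,ww}. The set $A$ is studied in \cite{asw,as} and, as a boundary conformal loop ensemble, in \cite{msw-perc}. A statement about the shrinking of nested $\CLE_4$ loops is proved by a different method in \cite{app}. Filling a surface by collapsing two transverse foliations is the mechanism behind the Cannon--Thurston map \cite{ct}.

\medskip
\noindent\textbf{Perimeter cascades.}
Cascades of loop lengths in planar maps were introduced in \cite{ccm}. Derivative martingales with an inverse exponential limit appear in \cite{ads,adh}, and this law is known for the area of the critical disk \cite{ahps}.

\subsection{Outline}\label{subsec-outline}

Section~\ref{sec-cascade} collects properties of the cascade, and Section~\ref{sec-jt} finds it in the JT disk. Section~\ref{sec-loops} proves the diameter estimate. Section~\ref{sec-lqg} finds the cascade in the LQG disk. Theorems~\ref{thm-curve} and~\ref{thm-encoding} are proved in Section~\ref{sec-depth}, and Theorem~\ref{thm-main} in Section~\ref{sec-mating}. The appendices prove the welding identity and the locality of $\fm$. The letter $K$ denotes a finite constant which may change from line to line.

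\section{The Cauchy cascade}\label{sec-cascade}

In this section we give a criterion for recognizing a Cauchy excursion and describe the geometry of its graph. We then show that a cascade carries only one self-similar notion of mass.

\subsection{Cauchy excursions}\label{subsec-excursions}

Let $p_t^+$ be the transition density of the Cauchy process killed on leaving $(0,\infty)$. Let $N(t,\cdot)$ be its excursion entrance density at time $t$, normalized to have mass $t^{-1/2}$, so that $\int p_t^+(s,s')N(r,s')\dd s'=N(t+r,s)$. By \cite[Lemmas~3.9 and~3.10]{ang}, $N$ is the only nonnegative function, up to null sets, such that
\begin{equation}\label{eq-N}
N(\ell,s)=N(s,\ell),\qquad N(a\ell,as)=a^{-3/2}N(\ell,s),\qquad \int_0^\infty N(\ell,s)N(r,s)\dd s=\frac1{(\ell+r)^2}.
\end{equation}
By the Vervaat identity for stable processes \cite{chaumont}, the values of a Cauchy excursion $T$ of duration $b$ at times $y_1<\dots<y_k$ have joint density
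\begin{equation}\label{eq-fdd}
b^2N(y_1,s_1)\,p^+_{y_2-y_1}(s_1,s_2)\cdots p^+_{y_k-y_{k-1}}(s_{k-1},s_k)\,N(b-y_k,s_k).
\end{equation}
The path tends to zero at both ends. On compact subintervals of $(0,b)$ it is bounded away from zero, and the law of its increments is absolutely continuous with respect to that of the Cauchy process.

The next lemma isolates the argument of \cite[Proposition~4.1]{ang}, so that we can apply it to both surfaces.

\begin{lemma}\label{lem-split}
For $b>0$, let $\mathsf P_b$ be the law of a random measurable function $T:(0,b)\to(0,\infty)$, and assume that $\mathsf P_b$ is the image of $\mathsf P_1$ under $T\mapsto bT(\cdot/b)$. Suppose that for a.e.\ $\ell,r>0$, the law of $\bigl(T|_{(0,\ell)},\,T(\ell),\,T(\ell+\cdot)\bigr)$ under $(\ell+r)^{-2}\mathsf P_{\ell+r}$ is $\mathsf A_{\ell,s}\otimes ds\otimes\mathsf A'_{r,s}$, where $|\mathsf A_{\ell,s}|=|\mathsf A'_{\ell,s}|=N(\ell,s)$. Then $T$ agrees almost everywhere with a Cauchy excursion.
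\end{lemma}

\begin{proof}
Take the law of $(T(\ell),T(\ell+t))=(s,s')$ under $(\ell+t+r)^{-2}\mathsf P_{\ell+t+r}$ and divide it by $N(\ell,s)N(r,s')$. Splitting at $\ell$ shows that the result does not depend on $\ell$. Splitting at $\ell+t$ shows that it does not depend on $r$. Write it as $ds\,k_t(s,ds')$. The law of $T(\ell)$ gives, for a.e.\ $s,t,r$,
\[
\int k_t(s,ds')N(r,s')=N(t+r,s)=\int p_t^+(s,s')N(r,s')\dd s'.
\]
Multiply by $N(r,a)$ and integrate in $r$. By \eqref{eq-N}, the measures $k_t(s,ds')$ and $p_t^+(s,s')\dd s'$ give the same finite integral to $(s'+a)^{-2}$ for all $a>0$, so they are equal. The splitting is also a Markov property, so \eqref{eq-fdd} holds for a.e.\ $y_1<\dots<y_k$ and a.e.\ $b$, hence for all $b$ by scaling. This determines the law of $T$ as a function modulo null sets.
\end{proof}

For a Cauchy excursion $T$ with jumps $(x_i,\eps_ib_i)$, define its \emph{histogram}
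\[
H=\{(x,t):0<x<b,\ 0<t<T(x-)\wedge T(x)\}.
\]
This is a Jordan domain bounded by $[0,b]\times\{0\}$ and the completed graph $\Gamma$ of $T$. The points $(x,T(x-))$ and $(x,T(x))$ are the \emph{tips over $x$}. The rest of $\Gamma$ consists of the interiors of the \emph{walls}
\[
w_i(t)=(x_i,\,T(x_i-)+\eps_it),\qquad 0\le t\le b_i .
\]
A \emph{crossbar} is a maximal horizontal segment in $H$. Let $\approx$ be the equivalence relation on $\Gamma$ generated by identifying the two ends of each crossbar, of each wall, and of $\Gamma$.

For $y\in(0,b)$, let $I_y(x)$ be the infimum of $T$ between $x$ and $y$. Given a countable set $\X\subset(0,b)$ independent of $T$, let $\cH(T)$ be the union over $y\in\X$ of the closed ranges of the functions $I_y$. Let $\cL(T)$ be the set of $x\in(0,b)$ such that, for some $y\in\X\setminus\{x\}$, the function $I_y$ is nonconstant in every neighborhood of $x$.

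\begin{lemma}\label{lem-ladder}
Almost surely $\cH(T)$ has zero $\frac12$-dimensional Hausdorff measure. Any fixed set of zero $\frac12$-dimensional Hausdorff measure is almost surely disjoint from $\cL(T)$.
\end{lemma}

\begin{proof}
By absolute continuity it suffices to treat the ladder heights and ladder times of a Cauchy process. The closure of each is the range of a stable subordinator of index $\frac12$ \cite[Chapter~VIII]{bertoin}. Such a range has zero $\frac12$-dimensional measure \cite{tw}. It meets $[a,a+\delta]$ with probability at most $K\sqrt{\delta/a}$, and summing over a cover gives the second claim.
\end{proof}

\subsection{The mass of a cascade}\label{subsec-mass}

Let $\cG_n=\sigma(T_\bu:|\bu|<n)$. Call a family $(X_\bu)$ of finite nonnegative random variables \emph{self-similar} if, for each $n$, the families $(b_\bu^{-2}X_{\bu\bv})_\bv$ with $|\bu|=n$ are independent copies of $(b^{-2}X_\bv)_\bv$ and are jointly independent of $\cG_n$.

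\begin{proposition}\label{prop-mass}
Almost surely $\max_{|\bu|=n}b_\bu\to0$, and $D_n=\sum_{|\bu|=n}b_\bu^2\log b_\bu^{-2}$ converges to a limit $D$ with the law of $b^2/E$. Let $D_\bu$ be the corresponding limit for the descendants of $\bu$. If $(X_\bu)$ is self-similar and $X_\bu\ge\sum_iX_{\bu i}$ for all $\bu$, then equality holds, and $X_\bu=aD_\bu$ for all $\bu$ and some constant $a\ge0$.
\end{proposition}

\begin{proof}
Take $b=1$. The jumps of $T_\emptyset$ are those of a Cauchy bridge, so their intensity is $dz/(\pi z^2(1+z^2))$. Hence
\begin{equation}\label{eq-biggins}
\E\sum_ib_i^{2\theta}=\frac1{\cos(\pi(\theta-1))},\qquad |\theta-1|<\tfrac12 .
\end{equation}
In particular $W_n=\sum_{|\bu|=n}b_\bu^2$ is a nonnegative martingale, so it converges. Since $W_1$ is not constant, on the event $\max_{|\bu|=n}b_\bu\ge\delta$ the increment $|W_{n+1}-W_n|$ exceeds some $\delta'>0$ with conditional probability at least $\delta'$. The conditional Borel--Cantelli lemma gives $\max_{|\bu|=n}b_\bu\to0$.

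\smallskip
\noindent\textbf{Step 1: The law of $D$.}
Write the Cauchy process as $B_{\sigma}$, where $B$ is a Brownian motion and $\sigma$ is an independent stable subordinator of index $\frac12$. Given the Cauchy path, the jumps of $\sigma$ are independent. The one attached to a jump $z$ has density proportional to $t^{-2}e^{-z^2/2t}$, which is the law of $z^2/2E$. Given $B_{\sigma_1}=0$, the variable $\sigma_1$ has the law of $1/2E$. Therefore
\begin{equation}\label{eq-fixed}
1/E\overset d=\sum_ib_i^2/E_i
\end{equation}
with independent copies $E_i$. Put $\varphi(s)=\E e^{-s/E}$. By \eqref{eq-fixed}, $M_n(s)=\prod_{|\bu|=n}\varphi(sb_\bu^2)$ is a bounded martingale with mean $\varphi(s)$. Since $-\log\varphi(s)\sim s\log(1/s)$ as $s\downarrow0$, we have $-\log M_n(s)=(1+o(1))sD_n$. So $D_n$ converges, and its limit has Laplace transform $\varphi$.

\smallskip
\noindent\textbf{Step 2: Equality holds.}
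Let $Y_\bu=X_\bu-\sum_iX_{\bu i}$ and $S_n=\sum_{|\bu|=n}Y_\bu\wedge b_\bu^2$, so $\sum_nS_n\le X_\emptyset<\infty$. Suppose $\alpha=\E[Y_\emptyset\wedge1]>0$. As $0\le S_n\le W_n$ and $\E[S_n\mid\cG_n]=\alpha W_n$, we have $S_n\ge\alpha W_n/2$ with conditional probability at least $\alpha/2$.

The terms of $D_n$ with $\log b_\bu^{-2}\le n$ add up to at most $nW_n$. The other terms have total mean $\E[\xi_n;\xi_n>n]$, where $\xi$ is a random walk whose steps are centered and have exponential moments by \eqref{eq-biggins}. This mean tends to zero. Since $D>0$, there is $\delta>0$ such that $\P(S_n\ge\delta/n)\ge\delta$ for all large $n$. Choose $K$ with $\P(\sum_kS_k>K)<\delta/2$. Then $K\ge\sum_n\E[S_n;\sum_kS_k\le K]=\infty$, a contradiction.

\smallskip
\noindent\textbf{Step 3: Uniqueness.}
By Step~2, the law of $X_\emptyset$ solves the same fixed-point equation as \eqref{eq-fixed}. The weights $b_i^2$ are nonlattice, and the function $\theta\mapsto\E\sum_ib_i^{2\theta}$ first equals one at $\theta=1$ and is finite at some $\theta<1$. Under these conditions the nonnegative solutions are unique up to a scale factor \cite[Section~2]{abm}. So $X_\emptyset\overset d=a/E$. Then $\E[e^{-sX_\emptyset}\mid\cG_n]=M_n(as)\to e^{-saD}$ for every $s>0$, which forces $X_\emptyset=aD$. The same applies to each $\bu$.
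\end{proof}

\section{Pockets of a JT disk}\label{sec-jt}

In this section we show that a JT disk is a gluing of the histograms of a Cauchy cascade. The idea is to turn the exploration of \cite{ang} by a right angle, so that it runs along the base.

\subsection{Inputs}\label{subsec-inputs}

We use the following results of \cite{ang}. The first, and the cutting identity in the second, are the statements quoted there from the companion paper.
\begin{enumerate}[label=(J\arabic*)]
\item \cite[Proposition~3.2]{ang}. Almost surely $F$ extends continuously to $\ol{\D_+}$.
\item \cite[Theorem~3.3, Propositions~3.6 and~3.7]{ang}. For a.e.\ $\ell,r$, cut a sample of $(\ell+r)^{-2}\P_{\ell+r}$ along the vertical ray from the base point $\ell$. The two pieces have joint law $\int\mathsf S(\ell,s)\otimes\mathsf S(s,r)\dd s$, where $s$ is the length of the ray and $|\mathsf S(\ell,s)|=N(\ell,s)$.
\item \cite[Proposition~5.4]{ang}. Sample $b$ from $b^{-3}db$, glue two independent samples of $\P_b$ along their bases, and mark a uniform point of the seam. The law of this pointed surface is unchanged when the horizontal direction is turned by $\pi/2$.
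\item \cite[Lemmas~4.3 and~5.1, Propositions~4.4 and~5.2, Corollary~5.7]{ang}. Let $(p_t)$ be the vertical ray from a uniform base point of $\cS\sim\P_b$. There is a positive c\`adl\`ag process $(L,R)$ such that, almost surely for all $t>0$ before the end of the ray, the horizontal chord through $p_t$ extends for lengths $L_{t-}\wedge L_t$ and $R_{t-}\wedge R_t$ on the two sides. The chords through $p_q$ converge uniformly as $q\uparrow t$ and as $q\downarrow t$ along dyadic times. At a jump time only one coordinate jumps. The longer limit is then the chord through $p_t$, prolonged on that side by a second chord whose length is the size of the jump. Given $(L,R)$, the surfaces cut off by these second chords are independent JT disks with the given base lengths.
\end{enumerate}

\subsection{The histogram decomposition}\label{subsec-histogram}

By (J1), $F$ has the following property, as in \cite[Lemma~A.1]{ang}:
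\begin{equation}\label{eq-light}
\text{if $E_n\subset\ol{\D_+}$ are connected and $\diam F(E_n)\to0$, then $\diam E_n\to0$.}
\end{equation}
Indeed, otherwise $F$ would be constant on a nondegenerate continuum, which the identity theorem and Schwarz reflection rule out.

\begin{proposition}\label{prop-jt}
Let $\cS\sim\P_b$. There is a Cauchy excursion $T$ of duration $b$, with histogram $H$, and an embedding $\iota:\ol H\to\ol{\D_+}$ such that $F(\iota(x,t))=x+it$. It maps the bottom side onto the base, tips to points of the rough boundary, and walls to vertical chords. The first-generation pockets are the regions cut off by these chords. Given $T$, they are independent with laws $\P_{b_i}$.
\end{proposition}

\begin{proof}
Let $T(x)$ be the length of the vertical ray from the base point $x$. Parallel rays do not meet, so (J2) gives the hypothesis of Lemma~\ref{lem-split}. Thus $T$ agrees a.e.\ with a Cauchy excursion, and we replace it by that version.

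Glue $\cS$ to a second disk as in (J3), with marked point $x_0$. By (J3), the part to the right of the vertical chord through $x_0$ is a JT disk with a uniform base point. It is conditionally independent of the left part given the lengths of the two halves of that chord. Apply (J4) to it. The ray $(p_t)$ is the part $[x_0,b)$ of the base of $\cS$, and $L_t=T(x_0+t)$. So for every $x>x_0$ the ray from $x$ has length $T(x-)\wedge T(x)$, and at a jump the nearby longer rays converge to this ray followed by a chord. Given $T$, the surfaces cut off by these chords are independent JT disks. Since $x_0$ is uniform and independent of $\cS$, the same statements hold on all of $(0,b)$. Scaling allows us to fix $b$.

For $(x,t)\in H$, let $\iota(x,t)$ be the point at distance $t$ along the ray from $x$. This map is continuous because $F$ is a local homeomorphism. A Jordan domain is uniformly locally connected, so \eqref{eq-light} makes $\iota$ uniformly continuous. Its extension to $\ol H$ is injective because $F$ is a left inverse. Each tip is a limit of tips over continuity points, whose images are endpoints of rays and lie on the rough boundary. The walls are mapped to the chords found above. Hence $\iota(\Gamma)$ is a simple arc from $-1$ to $1$ which leaves the rough boundary exactly along these chords. The description of the pockets follows.
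\end{proof}

Iterating, we obtain pockets $\cS_\bu$, embeddings $\iota_\bu$ and a Cauchy cascade $(T_\bu)$. The base of $\cS_{\bu i}$ is parametrized from left to right by $\iota_\bu\circ w_{\bu i}$, and the rays turn left on entering it if and only if $\eps_{\bu i}=1$. Let $R_\bu$ be the rough boundary of $\cS_\bu$, including its endpoints. The arc $\iota_\bu(\Gamma_\bu)$ meets $R_\bu$ in monotone order. So there are continuous nondecreasing surjections
\begin{equation}\label{eq-system}
\chi_\bu:R_\bu\to[0,b_\bu]\quad\text{whose nondegenerate fibers are exactly }R_{\bu i}=\chi_\bu^{-1}(x_{\bu i}),
\end{equation}
and the endpoints of $\chi_\bu^{-1}(x)$ are the images of the tips over $x$.

\begin{corollary}\label{cor-jt}
Almost surely $\max_{|\bu|=n}\diam\cS_\bu\to0$ in $\ol{\D_+}$. The surface $\cS$ and its cascade determine each other. There is $c'\in(0,\infty)$ such that $\fm(R_\bu)=c'D_\bu=\sum_i\fm(R_{\bu i})$ for all $\bu$.
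\end{corollary}

\begin{proof}
By Proposition~\ref{prop-mass} and \eqref{eq-light}, the bases of generation $n$ are uniformly small crosscuts of $\D_+$. Each pocket is the side of its base not containing $[-1,1]$, so it is small too. Hence the histograms and bases exhaust the interior of $\cS$, and the cascade describes how they are glued.

By Lemma~\ref{lem-local}, $\fm$ has no atoms and its restriction to $R_\bu$ is the quantum boundary length of $\cS_\bu$. The arc $R_1$ is a compact subset of the open semicircle, so the JT disk $\cS_1$ has finite total mass, and hence so does $\cS$. Now apply Proposition~\ref{prop-mass} to $X_\bu=\fm(R_\bu)$.
\end{proof}

This also proves Corollary~\ref{cor-length}.

\section{Loops of the Gaussian free field}\label{sec-loops}

The goal of this section is the following estimate, which concerns $h$ alone. The constant must not depend on the domain, since we will apply the estimate inside the loops themselves.

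\begin{proposition}\label{prop-diam}
There is a universal constant $K$ such that, for the GFF in any bounded simply connected domain $U$, the first-generation loops satisfy $\E\sum_O\diam(O)^2\le K\Area(U)$.
\end{proposition}

\subsection{Level lines}\label{subsec-level}

We recall some facts from \cite{ww,asw}; see also \cite[Sections~2.1 and~3.2.1]{as}. Given any of the curves below, $h$ restricts to independent GFFs in the complementary components. Their boundary values are $0$ on $\partial\D$, $\lambda$ on the right side of a curve, and $-\lambda$ on its left side.
\begin{enumerate}[label=(L\arabic*)]
\item The level line $\eta$ from $z\in\partial\D$ to $w\in\partial\D$ is a simple $\SLE_4(-1;-1)$ curve determined by $h$. Each component of $\D\setminus\eta$ is a \emph{bead}: a Jordan domain bounded by an arc of $\partial\D$, its \emph{outer side}, and one side of a piece of level line, its \emph{inner side}. The inner side runs from the \emph{opening point} to the \emph{closing point}.
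\item In a bead $B$, the level line $\zeta_B$ from the closing point to the opening point is an $\SLE_4$ with one force point of weight $-1$, placed on the outer side. It meets the inner side only at its endpoints. It cuts $B$ into new beads and a loop $O_B$, bounded by $\zeta_B$ and the inner side. Iterating produces every loop, and $A$ is the closure of the union of the curves used. The set $A$ has zero area and does not depend on $z$, $w$ or the order of exploration.
\item Let $w'$ be a point on the outer side of a bead $B$ of $\eta$. The level line from $z$ to $w'$ follows $\eta$ until $B$ is closed, and afterwards stays in $\ol B$ without returning to $\eta$. It follows $\zeta_B$ until $\zeta_B$ closes the bead whose outer side contains $w'$.
\end{enumerate}
By (L3), each bead cut out by $\zeta_B$ is a bead of the level line to $w'$ when $w'$ is close enough to the opening point of $B$. By induction, given a countable dense set of targets, every loop is $O_B$ for a bead $B$ of the level line from $z$ to one of them. We call the excursions of these curves away from $\partial\D$ \emph{arcs}. Distinct arcs are disjoint in $\D$.

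We need crossing estimates, uniformly in $\kappa$ for use in Appendix~\ref{app-weld}. Following Kemppainen and Smirnov \cite{ks}, a crossing of an annulus whose inner circle meets the boundary of the domain is \emph{unforced} if it takes place in a component which does not separate the endpoints of the curve.

\begin{lemma}\label{lem-ks}
Let $\kappa\in[3,4]$ and $\rho_L,\rho_R\in\{-1,0\}$. Then $\SLE_\kappa(\rho_L;\rho_R)$ satisfies the crossing condition of \cite{ks}, with uniform constants. In particular, there are $\Delta>0$ and $\Delta_n\to\infty$ such that, for an annulus with radii $r<R$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item in any Jordan domain, an unforced crossing has probability at most $K(r/R)^\Delta$;
\item in $\D$, making $n$ crossings has probability at most $K_n(r/R)^{\Delta_n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the curve from $0$ to $\infty$ in $\HH$, with force points $V^L\le0\le V^R$ in arbitrary positions. We show that it meets $B(1,\delta)$ with probability at most $2(4\delta)^{1/32}$. Let $g_t$ be the Loewner maps and $W$ the driving function. Until $1$ is swallowed, put $V=g_t(0+)$ and
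\[
Z=g_t(1)-W,\qquad J=\frac{V-W}Z,\qquad Y=1-J,\qquad \Upsilon=\frac{g_t(1)-V}{g_t'(1)}.
\]
The drift $a$ of $W$ is at most $1/(V-W)$, so $aZ\le1/J$. In the time $ds=dt/Z^2$, It\^o's formula gives
\[
d\log\Upsilon=-\frac{2Y}J\dd s,\qquad d\log Y=\Bigl(-\frac2J+aZ+\frac\kappa2-2\Bigr)ds+\sqrt\kappa\dd B_s .
\]
The second drift is at most $-1/J$, so $Y^{1/4}$ has drift at most $-Y^{1/4}/(8J)$. Hence $\Upsilon^{-1/32}(1+Y^{1/4})$ is a positive supermartingale started from $2$. By Koebe's theorem the hull is at distance at least $\Upsilon/4$ from $1$. The claimed bound follows, and it holds for $B(x,\delta|x|)$, $x\in\R\setminus\{0\}$, by scaling and reflection.

A curve which crosses a quadrilateral of large modulus not separating $0$ from $\infty$ must meet such a ball with small $\delta$. By the Markov property, this gives Condition~C2 of \cite{ks}; the same reduction is used for level lines in \cite{pw}. Statements (a) and (b) are consequences of that condition \cite[Sections~2 and~3]{ks}.
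\end{proof}

\subsection{The diameter estimate}\label{subsec-diameter}

\begin{lemma}\label{lem-count}
For each $\delta>0$, the number of arcs and the number of first-generation loops in $\D$ with diameter at least $\delta$ have finite second moments.
\end{lemma}

\begin{proof}
Each loop not containing $0$ is separated from $0$ by an arc of its boundary with comparable diameter, and an arc borders at most two loops. So it suffices to count arcs.

For one level line, let $M$ be the largest number of non-overlapping subcurves of diameter at least $\delta/4$. Cover $\D$ by $Kr^{-2}$ balls of radius $r$. If $M>nKr^{-2}$, then an annulus around one of them with radii $r$ and $\delta/16$ is crossed $n$ times. By Lemma~\ref{lem-ks}(b), $M$ has moments of all orders.

Now fix a small $r$, and draw the level lines from $1$ to finitely many boundary points with spacing at most $r$. By (L3), the complementary components are beads whose outer sides have diameter at most $r$. The number of arcs of diameter at least $\delta$ drawn so far has all moments, and so does the number of beads of diameter at least $\delta$.

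Fix such a bead and a point $x$ on its outer side, and iterate (L2) inside it. Call an arc \emph{long} if it leaves $B(x,\delta/3)$. A new bead can contain long arcs only if its inner side is a long arc. At the start of $\zeta_B$, and after each of its long arcs, the rest of $\zeta_B$ is a curve of the same type in a bead whose outer side lies in $B(x,2r)$. Another long arc would be an unforced crossing. By Lemma~\ref{lem-ks}(a), this has conditional probability at most $1/3$ if $r$ is small. So the long arcs are dominated by a Galton--Watson tree with geometric offspring of mean $1/2$, whose size has a finite second moment.
\end{proof}

In particular, $A\cap\D$ is a locally finite union of disjoint arcs.

\begin{proof}[Proof of Proposition~\ref{prop-diam}]
Let $f:\HH\to U$ be conformal, and work with the loops in $\HH$. Their law is invariant under translations and dilations. Let $M$ be the number of loops of diameter greater than $1/2$ which meet $[0,1]^2$, and let $R$ be the largest of their diameters. Lemma~\ref{lem-count} gives $\E M^2<\infty$. By the proof of Lemma~\ref{lem-ks}, the level line from $-\sqrt r$ to $\sqrt r$ stays in $\{2<|z|<r\}$ except with probability $Kr^{-1/64}$. It lies in $A$, so on this event $R\le2r$. Therefore
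\begin{equation}\label{eq-MR}
\E\bigl[M(2+\log_2^+R)^2\bigr]<\infty .
\end{equation}

For a dyadic interval $I$, let $a_I$ be the diameter of the image under $f$ of $3I\times[|I|/2,|I|]$. By the mean value inequality and bounded overlap, $\sum_Ia_I^2\le K\int_\HH|f'|^2=K\Area(U)$.

Let $O$ be a loop with $2^{k-1}<\diam O\le2^k$. It touches $\R$, so it lies below height $2^k$. Join any two points of $O$ by going vertically to height $2^k$, then horizontally, then down. Each vertical part uses one box of each scale, and the corresponding squares $\hat I=I\times[0,|I|]$ meet $O$. The Cauchy--Schwarz inequality gives
\[
\diam f(O)^2\le K\sum_{I:\ \hat I\cap O\neq\emptyset,\ |I|<2\diam O}\Bigl(2+\log_2^+\frac{\diam O}{|I|}\Bigr)^2a_I^2 .
\]
Sum over $O$ and take expectations. By invariance, the coefficient of each $a_I^2$ is bounded by a constant times \eqref{eq-MR}.
\end{proof}

\section{Loops on a critical LQG disk}\label{sec-lqg}

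In this section we prove the first assertion of Theorem~\ref{thm-encoding}, and describe $A$ as a quotient of the graph of a Cauchy excursion.

\subsection{Cutting along a level line}\label{subsec-cutting}

For $\gamma$ close to or equal to $2$ and $W\in[2,3]$, consider the field $Y_{\Re z}+\phi^\dagger(z)$ on $\R\times(0,\pi)$. Here $\phi^\dagger$ is the lateral part of a free-boundary GFF. The processes $(Y_t)_{t\ge0}$ and $(Y_{-t})_{t\ge0}$ are independent copies of $B_{2t}-(W/\gamma-\gamma/2)t$ conditioned to stay negative. Call $\R$ the \emph{inner side}. Weight the law by the quantum length of the inner side raised to the power $2W/\gamma^2-1$, and add a constant to make that length one. Let $\mathsf B_W^\gamma$ be the resulting law of a surface marked at $\pm\infty$. This is the weight-$W$ quantum disk of \cite{dms,ahs}, conditioned on one side length. A sample of $\mathsf B_2^2$, rescaled to total boundary length $b$ and with one marked point forgotten, has law $\Q_b$.

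A \emph{unit chain} is obtained from a Brownian bridge of duration one by attaching to each excursion interval an independent sample of $\mathsf B_3^2$, rescaled so that its inner side has the length of the interval.

\begin{proposition}\label{prop-weld}
Let $\gamma=2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Cut a sample of $\Q_b$ by an independent $\SLE_4(-1;-1)$ from the root to a point chosen uniformly from boundary length. After rescaling so that the curve has length one, the two sides are independent unit chains.
\item Cut a sample of $\mathsf B_3^2$ by an independent $\SLE_4$ between its marked points, with one force point of weight $-1$ on the outer side. The piece adjacent to the inner side, rooted at either marked point and rescaled to boundary length one, has law $\Q_1$. It is independent of the collection of all other pieces, and in particular of the length of the curve.
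\end{enumerate}
In both cases, the boundary measures of the pieces on the two sides define the same measure on the curve. This measure is finite, has full support and has no atoms.
\end{proposition}

We prove this in Appendix~\ref{app-weld}. Boundary length is unchanged on passing to a subdomain that shares a boundary arc and is chosen independently of the field. Hence a piece of level line has the same length in all the decompositions below.

Let $\beta:[0,b]\to\partial\D$ be the counterclockwise parametrization by quantum length from the root. Let $\eta^x:[0,T(x)]\to\ol\D$ be the level line from $\beta(0)$ to $\beta(x)$, parametrized by quantum length.

\begin{lemma}\label{lem-T}
The function $T$ agrees almost everywhere with a Cauchy excursion of duration $b$.
\end{lemma}

\begin{proof}
Rescale a sample of $\mathsf B_3^2$ by a factor drawn from $s^{-3/2}ds$. Up to a constant, the result is the unweighted field plus an independent constant $a$ drawn from $e^{-a/2}da$, so its law is symmetric in the two sides. The side lengths of a Poisson process of such surfaces therefore form a two-dimensional stable subordinator of index $\frac12$ with exchangeable coordinates. Running it for a time drawn from Lebesgue measure and conditioning the inner length to be $s$ gives a unit chain rescaled by $s$. The outer length of a unit chain is not constant, by Proposition~\ref{prop-weld}(a). So this stable law is nondegenerate and has a density. Its potential density $\tilde N$ is symmetric and homogeneous of degree $-3/2$. Normalize it so that the outer length of the chain rescaled by $s$ has law $s^{1/2}\tilde N(\ell,s)\dd\ell$.

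Now draw $b$ from $db/b$ in Proposition~\ref{prop-weld}(a). The two outer lengths have law $(\ell+r)^{-2}d\ell\,dr$. The length $s$ of the curve has law $ds/s$, and given $s$ the two sides are independent unit chains rescaled by $s$. Thus $\tilde N$ satisfies \eqref{eq-N}, so $\tilde N=N$. By (L3), the restrictions of $T$ to $(0,\ell)$ and $(\ell,b)$ are determined by the respective chains and the independent GFFs on them. Lemma~\ref{lem-split} applies.
\end{proof}

From now on $T$ is the c\`adl\`ag version, and we use the notation of Section~\ref{subsec-excursions}. Let $\X=\{y_1,y_2,\dots\}$ consist of independent uniform points of $(0,b)$.

\subsection{Geometry of jumps}\label{subsec-jumps}

\begin{proposition}\label{prop-quotient}
Almost surely there are a bijection $i\mapsto O_i$ from the jumps of $T$ to the first-generation loops, and a continuous surjection $\pi:\Gamma\to A$, such that:
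\begin{enumerate}[label=\textup{(\alph*)}]
\item $\pi$ sends the tips over $x$ to $\beta(x)$;
\item $O_i$ has height $\eps_i\lambda$ and root $\beta(x_i)$, and $\beta_i=\pi\circ w_i$ is the clockwise parametrization of $\partial O_i$ by quantum length;
\item $\pi(p)=\pi(q)$ if and only if $p\approx q$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $x\in\X$, let $Z_x=\{w:\beta(w)\in\eta^x\}$. By Proposition~\ref{prop-weld}(a), $Z_x$ is a Cantor set on each side of $x$, and $\eta^x$ visits its points in order towards $x$. Let $m_x(y)$ be the first time that $\eta^x$ hits the image under $\beta$ of the closed interval between $y$ and $x$. By (L3), for $y\in\X$ the curves $\eta^x$ and $\eta^y$ agree until time $m_x(y)$, so $T(y)\ge m_x(y)$.

Call a bead of $\eta^x$ \emph{early} if its outer side is $\beta([u,v])$ with $u<v<x$. Write its inner side as $\eta^x([s,s'])$. Then $m_x=s'$ on $(u,v]$ and $T\ge s'$ on $[u,x]$. We treat early beads and upward jumps. The other beads and the downward jumps are symmetric.

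\smallskip
\noindent\textbf{Step 1: Contact points.}
Suppose $\eta^x(t)=\beta(w)$ with $0<t<T(x)$. We claim that $T(w+)=t$ if $w$ is a limit of $Z_x$ from the right, and $T(w-)=t$ if it is a limit from the left.

For a bead, consider the median of $(T(y)-s')/(s'-s)$ over $y\in(u,v)$. It is a finite function of the rescaled bead and its GFF. Given the intervals $(s,s')$, these medians are therefore i.i.d. So there is $K$ such that almost surely every time interval containing infinitely many bead intervals contains infinitely many with median at most $K$. Beads accumulate at $w$ from the side in question, and their intervals shrink to $t$. Hence there are $y_k\to w$ from that side with $T(y_k)\to t$, which proves the claim.

Applied to $w=v$, the claim gives $T(v+)=s'$. Hence
\begin{equation}\label{eq-inf}
m_x(y)=I_x(y)\qquad\text{for }y\notin Z_x .
\end{equation}

\smallskip
\noindent\textbf{Step 2: Loops are jumps.}
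For an early bead $B$, Step~1 gives $T(u-)=s$. Let $|\zeta_B|$ be the length of $\zeta_B$. This curve hits points $\beta(w_k)$ with $w_k\downarrow u$, at times $t_k\uparrow|\zeta_B|$. By (L3), $\eta^y(s'+t_k)=\beta(w_k)$ for $y\in\X\cap(u,w_k)$. By Step~1, one of $T(w_k\pm)$ equals $s'+t_k$. Letting $k\to\infty$ gives $T(u)=s'+|\zeta_B|$. So $T$ jumps upward at $u$ by the length of $\partial O_B$.

The loop $O_B$ has height $\lambda$, and $\beta(u)$ is its first point on $\partial\D$. For $s\le t<T(u)$ and $y\in\X$ slightly larger than $u$, the point $\eta^y(t)$ lies on $\partial O_B$ at clockwise distance $t-s$ from $\beta(u)$. In particular, $u$ determines the loop.

Conversely, let $T$ jump upward at $u$. Choose $x\in\X$ with $x>u$ and $\inf_{[u,x]}T>T(u-)$. By \eqref{eq-inf}, the monotone function $m_x$ jumps at $u$, so $\beta(u)$ is the opening point of an early bead of $\eta^x$. This gives the bijection.

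Define $\pi$ by (a) and (b). It is continuous on each wall, and the diameters of the loops tend to zero by Lemma~\ref{lem-count}. So $\pi$ is continuous. Its image is $\partial\D\cup\bigcup_i\partial O_i=A$.

\smallskip
\noindent\textbf{Step 3: Crossbars are collapsed.}
Every crossbar contains a point $(x,t)$ with $x\in\X$. We claim that $\pi$ sends both of its ends to $\eta^x(t)$, and check this for the left end. If $t\in[s,s')$ for an early bead, then $T(u-)\le t$ and $T\ge s'>t$ on $[u,x]$. So the left end is $(u,t)$, whose image is $\eta^x(t)$ by Step~2. Otherwise $\eta^x(t)=\beta(w)$, where $w<x$ is a limit of $Z_x$ from the right. By Step~1 and \eqref{eq-inf}, the left end is the tip $(w,t)$, whose image is $\beta(w)$. Thus $p\approx q$ implies $\pi(p)=\pi(q)$. The argument also shows that if $\eta^x(t)=\beta(w)$, then one end of the crossbar is a tip over $w$.

\smallskip
\noindent\textbf{Step 4: Nothing else is collapsed.}
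Suppose $\pi(p)=\pi(q)=z$. Each interior point of a wall is the end of a crossbar. If $z\in\partial\D$, then Step~3 shows that $p$ and $q$ are equivalent to tips over points of $\beta^{-1}(z)$, so $p\approx q$.

If $z\in\D$, then $p$ and $q$ are ends of crossbars through points $(x,t)$ and $(y,t')$ with $x,y\in\X$ distinct, and $\eta^x(t)=\eta^y(t')$. By (L3) and \eqref{eq-inf}, $t=t'<m_x(y)=I_x(y)$. So the two crossbars coincide.
\end{proof}

\subsection{Conditional law of the loops}\label{subsec-law}

\begin{proposition}\label{prop-markov}
Given $T$, the rooted surfaces parametrized by the $O_i$, together with the fields $h|_{O_i}-\eps_i\lambda$, are independent. Each is a sample of $\Q_{b_i}$ with an independent zero-boundary GFF.
\end{proposition}

\begin{proof}
The statement about the fields is the Markov property of $h$ given $A$ and the heights. Let $\cD_i$ be the $i$th rooted surface, rescaled to boundary length one. It suffices to show that each $\cD_i$ has law $\Q_1$ and is independent of $(T,(\cD_{i'})_{i'\ne i})$.

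Fix $j$, a side of $\eta^{y_j}$, and a rank $k$. Let $B$ be the bead on that side with the $k$th longest inner side. Let $\cE$ be generated by the inner length intervals of all beads of $\eta^{y_j}$, the beads other than $B$, the beads cut out of $B$ by $\zeta_B$, the GFFs on these surfaces, and the points $y_{j'}$ with $j'\ne j$. Here the surfaces are rescaled so that $\eta^{y_j}$ has length one. By parts (a) and (b) of Proposition~\ref{prop-weld}, the rescaled surface $O_B$ has law $\Q_1$ and is independent of $\cE$.

The sum of the outer lengths recovers the scale, and then $y_j$. By (L3), $\cE$ also determines $T$, the index of $O_B$, and the surfaces of all other loops.

Now fix $i$, and choose the first $j$ for which $O_i=O_B$ for some bead $B$ of $\eta^{y_j}$. By \eqref{eq-inf}, this $j$ and the side and rank of $B$ are determined by $(T,\X)$. So the event that they take given values belongs to the corresponding $\cE$. Summing over these values gives the claim.
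\end{proof}

The laws $\Q_b$ and the law of $h$ are invariant under reflection, so we can repeat the construction in the mirror image of each loop. We obtain loops $O_\bu$, parametrizations $\beta_\bu$, sets $A_\bu\subset\ol{O_\bu}$ and maps $\pi_\bu:\Gamma_\bu\to A_\bu$. The paths $(T_\bu)$ form a Cauchy cascade. The height of $O_\bu$ is $\lambda$ times the sum of the signs along $\bu$.

\begin{lemma}\label{lem-separate}
Almost surely $\ol{O_{\bu ij}}\subset O_\bu$ for all $\bu,i,j$.
\end{lemma}

\begin{proof}
Take $\bu=\emptyset$. Every point of $\partial O_i\cap\partial\D$ can be written as $\eta^y(t)=\beta(w)$ with $y\in\X$ and $0<t<T(y)$. By \eqref{eq-inf}, $t\in\cH(T)$ and $w\in\cL(T)$. The first fact and Lemma~\ref{lem-ladder} show that $\beta_i^{-1}(\partial\D)$ has zero $\frac12$-dimensional measure. This set is determined by $T$, by Proposition~\ref{prop-quotient}(c). The second fact, applied inside $O_i$, gives $\partial O_{ij}\cap\partial O_i\subset\beta_i(\cL(T_i))$. Given $T$, the path $T_i$ is a Cauchy excursion, so Lemma~\ref{lem-ladder} shows that $\cL(T_i)$ misses $\beta_i^{-1}(\partial\D)$.
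\end{proof}

\section{Recovering the LQG disk from the cascade}\label{sec-depth}

In this section we let the number of generations tend to infinity, and prove Theorems~\ref{thm-curve} and~\ref{thm-encoding}.

\subsection{The space-filling curve}\label{subsec-curve}

\begin{lemma}\label{lem-shrink}
In a bounded simply connected domain $U$, the quantity $\E\sum_{|\bu|=n}\diam(O_\bu)^4$ is at most $K\diam(U)^2\Area(U)$ for $n\ge1$, and tends to zero as $n\to\infty$. In particular, $\max_{|\bu|=n}\diam O_\bu\to0$ almost surely.
\end{lemma}

\begin{proof}
Let $O_n(z)$ be the loop of generation $n$ around a fixed point $z$. By conformal invariance and Lemma~\ref{lem-separate}, the annuli $O_{2k}(z)\setminus\ol{O_{2k+2}(z)}$ have positive i.i.d.\ moduli. Their sum diverges, so $\diam O_n(z)\to0$ almost surely. Applying Proposition~\ref{prop-diam} in each loop of generation $n$ gives
\[
\E\sum_{|\bu|=n+1}\diam(O_\bu)^4\le K\,\E\sum_{|\bu|=n}\diam(O_\bu)^2\Area(O_\bu)=K\int_U\E\bigl[\diam(O_n(z))^2\bigr]\dd^2z .
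\]
The right side tends to zero by dominated convergence. The last claim follows because the maximum decreases with $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-curve}]
Take any nested family of closed intervals $R_\bu$ and maps $\chi_\bu$ satisfying \eqref{eq-system}. Such a family can be built by repeatedly replacing the points $x_{\bu i}$ by intervals. Parametrize $\omega_1$ as $\beta\circ\chi_\emptyset$. Then $\omega_{n+1}$ equals $\beta_\bu\circ\chi_\bu$ on each $R_\bu$ with $|\bu|=n$, and equals $\omega_n$ elsewhere.

Each step inserts closed curves whose diameters tend to zero, so each $\omega_n$ is continuous. All later curves map $R_\bu$ into $\ol{O_\bu}$. By Lemma~\ref{lem-shrink}, the $\omega_n$ converge uniformly to a curve $\omega$. The compact set $\omega(R_\bu)$ contains the boundaries of all descendants of $O_\bu$, whose union is dense in $\ol{O_\bu}$. We conclude that
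\begin{equation}\label{eq-omega}
\omega(R_\bu)=\ol{O_\bu},\qquad \omega=\beta_\bu(x)\ \text{ at the endpoints of }\chi_\bu^{-1}(x).
\end{equation}
Taking $\bu=\emptyset$ shows that the range of $\omega$ is $\ol\D$.
\end{proof}

The family $\mu_\phi(O_\bu)$ is self-similar by Proposition~\ref{prop-markov}, since area scales as the square of length. Proposition~\ref{prop-mass} gives a constant $c''\in(0,\infty)$ such that
\begin{equation}\label{eq-area}
\mu_\phi(O_\bu)=c''D_\bu=\sum_i\mu_\phi(O_{\bu i})\qquad\text{for all }\bu .
\end{equation}

\subsection{The conformal structure}\label{subsec-conformal}

Let $\cR_\bu$ be the pair $(O_\bu,\beta_\bu)$ up to conformal maps. We first show that changing one $\cR_\bu$ does not affect the conformal structure outside $O_\bu$.

\begin{lemma}\label{lem-rigid}
Consider any coupling of two copies of $(\cD,h)$, the second marked by primes. Suppose that $T_\bv=T'_\bv$ for $|\bv|<n$, and that $\cR_\bv=\cR'_\bv$ for all $|\bv|=n$ except possibly one word $\bu$. Then almost surely there is a homeomorphism $g$ of $\ol\D$ with $g\circ\beta_\bv=\beta'_\bv$ for $|\bv|\le n$, which is conformal on $\D\setminus\ol{O_\bu}$. If there is no exception, $g$ is a M\"obius map.
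\end{lemma}

\begin{proof}
On the loops of generation $n$, use the given conformal maps, and on $O_\bu$ use any homeomorphism with the right boundary values. Now go back one generation at a time. By Proposition~\ref{prop-quotient}(c), $\pi'_\bv\circ\pi_\bv^{-1}$ is a well-defined homeomorphism from $A_\bv$ to $A'_\bv$. It agrees with the maps already defined on the loops inside $O_\bv$. The diameters of these loops tend to zero in both copies, so we obtain a homeomorphism from $\ol{O_\bv}$ to $\ol{O'_\bv}$.

On $O_\bv\setminus\ol{O_\bu}$ this map is conformal off a locally finite union of disjoint arcs. A homeomorphism of an open set which is conformal off an $\SLE_4$ curve is conformal \cite[Theorem~8.1 and Section~7]{kms}. This applies to the arcs by absolute continuity away from the boundary.
\end{proof}

\begin{proposition}\label{prop-determined}
The cascade almost surely determines $\cR_\emptyset$.
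\end{proposition}

\begin{proof}
Fix $0\le a_1<a_2<a_3<a_4<b$, and let $m$ be the extremal distance in $\D$ between $\beta([a_1,a_2])$ and $\beta([a_3,a_4])$. Let $\Phi=\psi(\log m)$, where $\psi$ is smooth and compactly supported. Countably many such variables determine $\cR_\emptyset$, so it suffices to show that $\E\Var(\Phi\mid\cG_n)\to0$.

Given $\cG_n$, the $\cR_\bu$ with $|\bu|=n$ are independent, and they determine $\Phi$ by Lemma~\ref{lem-rigid}. Let $m^\bu$ and $\Phi^\bu$ be the values obtained after resampling $\cR_\bu$. Let $E_\psi$ be the event that $\log m$ lies in the support of $\psi$. The pair $(m,m^\bu)$ is exchangeable, so the Efron--Stein inequality gives
\begin{equation}\label{eq-es}
\E\Var(\Phi\mid\cG_n)\le\frac12\sum_{|\bu|=n}\E(\Phi-\Phi^\bu)^2\le\sum_{|\bu|=n}\E\bigl[(\Phi-\Phi^\bu)^2;E_\psi\bigr].
\end{equation}

Map $\D$ onto the rectangle $(0,\sqrt m)\times(0,1/\sqrt m)$, sending the two boundary arcs to the vertical sides. Let $d_\bu$ be the diameter of $O_\bu$ in these coordinates. We claim that $|\Phi-\Phi^\bu|\le Kd_\bu^2$ on $E_\psi$, where $K$ depends on $\psi$. Since $\psi$ is bounded, we may assume that $d_\bu$ is much smaller than both sides of the rectangle.

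Modify the function $\Re z$ within distance $Kd_\bu$ of $O_\bu$ so that it becomes constant near $\ol{O_\bu}$, keeps its values on the vertical sides, and has bounded gradient. Its Dirichlet energy is then at most $1+Kd_\bu^2$. The map $g$ of Lemma~\ref{lem-rigid} transfers it to the resampled surface with the same energy. By the Dirichlet principle, $m/m^\bu\le1+Kd_\bu^2$. The same argument with $\Im z$ gives $m^\bu/m\le1+Kd_\bu^2$, and the claim follows.

The map to the rectangle depends only on $\phi$, so it is independent of $h$. By Lemma~\ref{lem-shrink} and dominated convergence, $\E[\sum_{|\bu|=n}d_\bu^4;E_\psi]\to0$. Now use \eqref{eq-es}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-encoding}]
The first assertion was proved in Section~\ref{sec-lqg}. For the second, take two copies of $(\cD,h)$ which are conditionally independent given the cascade. By Proposition~\ref{prop-determined}, applied in every loop, $\cR_\bu=\cR'_\bu$ for all $\bu$. For each $n$, Lemma~\ref{lem-rigid} gives a M\"obius map matching the first $n$ generations. It is determined by $g\circ\beta=\beta'$, so it does not depend on $n$. After applying it, the two copies have the same loops with the same heights.

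The field $h$ is the limit in probability, as a distribution, of the function equal to the height on each loop of generation $n$. Hence $h=h'$. By \eqref{eq-area} and Lemma~\ref{lem-shrink}, the area measures agree. A log-correlated Gaussian field is determined locally by its critical chaos \cite{vihko}, and this extends to the disk by local absolute continuity. Hence $\phi=\phi'$.
\end{proof}

\section{Proof of the mating theorem}\label{sec-mating}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Couple $\cS$ and $(\cD,h)$ so that they have the same cascade. They determine each other by Corollary~\ref{cor-jt} and Theorem~\ref{thm-encoding}. On the base, let $\Pi=\beta\circ F$. On the rough boundary, let $\Pi$ be the curve $\omega$, parametrized using the arcs $R_\bu$ and maps $\chi_\bu$ of Section~\ref{subsec-histogram}. Then $\Pi$ is continuous and surjective, and (ii) follows from \eqref{eq-omega}.

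For (iii), put $c=c'/c''$. By Corollary~\ref{cor-jt} and \eqref{eq-area}, the arcs of generation $n$ carry all of $\fm$, the loops of generation $n$ carry all of $\mu_\phi$, and $\fm(R_\bu)=c\,\mu_\phi(O_\bu)$. Integrate a continuous function and use Lemma~\ref{lem-shrink}.

It remains to prove (i). The endpoints of $\chi_\bu^{-1}(x)$ are equal or joined by a chord; let $[x]_\bu$ be their class under $\sim$. For $p\in\Gamma_\bu$, set
\[
[p]_\bu=[x]_\bu\ \text{ if $p$ is a tip over $x$},\qquad [p]_\bu=[t]_{\bu i}\ \text{ if }p=w_{\bu i}(t).
\]
The two definitions agree at the ends of the walls.

\smallskip
\noindent\textbf{Step 1: The chords of $\cS$.}
Consider a crossbar of $H_\bu$, and the chord containing its image. If an end $p$ of the crossbar is a tip, then $\iota_\bu(p)$ is an endpoint of the chord. If $p=w_{\bu i}(t)$ lies inside a wall, the chord continues as the ray from the point $t$ on the base of $\cS_{\bu i}$, and stops at an endpoint of $\chi_{\bu i}^{-1}(t)$. In both cases, the endpoint of the chord lies in $[p]_\bu$, and its image under $\Pi$ is $\pi_\bu(p)$ by \eqref{eq-omega}. By Proposition~\ref{prop-quotient}(c), $\Pi$ identifies the two endpoints of this chord. The same proposition gives
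\begin{equation}\label{eq-classes}
\pi_\bu(p)=\pi_\bu(q)\quad\Longrightarrow\quad[p]_\bu=[q]_\bu .
\end{equation}

By Corollary~\ref{cor-jt}, every chord is a base or meets the image of some histogram $H_\bu$. In the second case it contains a crossbar or a ray of $H_\bu$, and a ray continues backwards as a crossbar of the parent unless $\bu=\emptyset$. So the chords not yet treated are the bases and the rays from the base of $\cS$. By \eqref{eq-omega}, $\Pi$ identifies their endpoints too. Hence $p\sim q$ implies $\Pi(p)=\Pi(q)$.

\smallskip
\noindent\textbf{Step 2: Points mapped to level lines.}
We claim that if $p\in R_\bu$ and $\Pi(p)=\pi_\bu(\tilde p)$ for some $\tilde p\in\Gamma_\bu$, then $p\in[\tilde p]_\bu$. By Lemma~\ref{lem-separate}, the closure of each $O_{\bu ijk}$ misses $A_\bu$, so $p$ lies in no $R_{\bu ijk}$. Thus $p$ is an endpoint of a fiber of $\chi_{\bu\bv}$ for some $|\bv|\le2$, and we use induction on $|\bv|$.

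If $\bv$ is empty, the claim follows from \eqref{eq-omega} and \eqref{eq-classes}. Otherwise $p\in R_{\bu i}$, where $i$ is the first letter of $\bv$. Then $\Pi(p)\in\ol{O_{\bu i}}\cap A_\bu=\partial O_{\bu i}$, so $\Pi(p)=\beta_{\bu i}(t)$ for some $t$. By induction, $p\in[t]_{\bu i}=[w_{\bu i}(t)]_\bu$, and this class equals $[\tilde p]_\bu$ by \eqref{eq-classes}.

\smallskip
\noindent\textbf{Step 3: Conclusion.}
Suppose $\Pi(p)=\Pi(q)$. Each base point is equivalent to a point of the rough boundary, so we may assume that $p$ and $q$ are distinct points of $R_\emptyset$. By Corollary~\ref{cor-jt}, there is a longest word $\bu$ with $p,q\in R_\bu$. The only points of $R_\bu$ mapped into the open loop $O_{\bu i}$ lie in $R_{\bu i}$. So the common image lies in $A_\bu=\pi_\bu(\Gamma_\bu)$, and Step~2 gives $p\sim q$.
\end{proof}

\appendix

\section{Conformal welding at \texorpdfstring{$\gamma=2$}{gamma=2}}\label{app-weld}

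This appendix proves Proposition~\ref{prop-weld} by letting $\gamma\uparrow2$, with $\kappa=\gamma^2$. For $\gamma<2$, we divide quantum lengths by $2(2-\gamma)$.

The input is \cite[Theorem~2.2]{ahs}. It states that cutting a weight-$(W_1+W_2)$ quantum disk by an independent $\SLE_\kappa(W_1-2;W_2-2)$ gives disks of weights $W_1$ and $W_2$, glued according to quantum length. Up to a constant, their joint law is $\int\mathcal M(W_1;\cdot,s)\otimes\mathcal M(W_2;s,\cdot)\dd s$, where $\mathcal M(W;s,\cdot)$ is the disk measure disintegrated over one side length.

For $W=1$, this measure has mass proportional to $s^{-2/\gamma^2}$, and after normalization it is the law of a \emph{$\gamma$-chain} rescaled by $s$. A $\gamma$-chain is defined like a unit chain, with beads of law $\mathsf B_{\gamma^2-1}^\gamma$ and with the zero set of a Bessel bridge of dimension $4/\gamma^2$. For $W=2$, the two side lengths have density proportional to $(\ell+r)^{-1-4/\gamma^2}$, and the marked points are independent samples from boundary length \cite[Proposition~A.8]{dms}.

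\begin{proof}[Proof of Proposition~\ref{prop-weld}]
\textbf{Step 1: Convergence of disks and chains.}
The boundary measure of $\phi^\dagger$ converges locally in probability to the critical one \cite[Section~4.1]{aps}. For each $p\in(-\infty,1)$, the $p$th moment of the mass of a unit interval is bounded as $\gamma\uparrow2$. This follows from Kahane's inequality and the formula $\Gamma(1-p\gamma^2/4)\Gamma(1-\gamma^2/4)^{-p}$ for the moments of the mean-one chaos on the circle \cite{remy}.

By comparing their stochastic differential equations, we can couple the processes $Y$ so that they converge locally uniformly and lie below a two-sided $-\sqrt2\,\mathrm{Bes}_3$ process $Y^*$. We have $\sum_k\E\exp(p\max_{[k,k+1]}Y^*)<\infty$ for $p>0$. So the ends of the strip carry uniformly little length, and both side lengths have bounded moments of each order $p<1$. The weights defining $\mathsf B_W^\gamma$ are therefore uniformly integrable. Hence $\mathsf B_W^\gamma$ converges in law, jointly with its boundary measure, as $(\gamma,W)\to(2,2)$ or $(2,3)$. The limiting measure has full support and no atoms, so this remains true in any embedding fixed by boundary lengths. In particular, the marked points of $\mathsf B_2^2$ are independent samples from boundary length.

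By H\"older's inequality, the outer length under $\mathsf B_{\gamma^2-1}^\gamma$ has a bounded moment of order $3/4$. The ranked excursion intervals of the Bessel bridge converge in law to those of the Brownian bridge, and the sum of their lengths to the power $2/3$ has bounded mean. So $\gamma$-chains converge to unit chains bead by bead. Moreover, the total inner and outer lengths of the beads of rank greater than $k$ tend to zero in probability as $k\to\infty$, uniformly in $\gamma$.

\smallskip
\noindent\textbf{Step 2: Convergence of curves.}
Let $W$ be the driving function and $V^L,V^R$ the force points, started at $0\pm$. Put $u=\log(V^R-V^L)$ and $\theta=(V^R-W)/(V^R-V^L)$. By It\^o's formula and scale invariance, $\theta$ is the stationary solution of
\[
d\theta=\tfrac12\bigl[(\rho_R+2)(1-\theta)-(\rho_L+2)\theta\bigr]du+\sqrt{\kappa\theta(1-\theta)/2}\dd B_u .
\]
It determines the driving function through $dt=\frac12e^{2u}\theta(1-\theta)\dd u$, $dV^R=e^u(1-\theta)\dd u$ and $W=V^R-e^u\theta$. So the driving functions converge in law as $\kappa\uparrow4$. By Lemma~\ref{lem-ks} and \cite[Theorem~1.5 and Corollary~1.7]{ks}, the curves converge jointly with them, uniformly in $\ol\D$ in the capacity parametrization.

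The curve touches the boundary when $\theta\in\{0,1\}$. On a side with $\rho=0$ this never happens. Near an endpoint with $\rho=-1$, the diffusion is comparable to a squared Bessel process of dimension $4/\kappa\le4/3$. Once close to that endpoint, it hits it quickly with probability close to one, uniformly in $\kappa$. Hence the sets of contact times on each side converge in the Hausdorff sense. So the boundary of each piece cut out by the limiting curve is a uniform limit of boundaries of pieces. By Rad\'o's theorem \cite[Theorem~2.11]{pommerenke}, the uniformizing maps converge uniformly up to the boundary.

\smallskip
\noindent\textbf{Step 3: The laws of the pieces.}
For (a), take $W_1=W_2=1$ and fix the length of the left side. Then the right chain, rescaled by the length of the curve, is a $\gamma$-chain independent of the left chain. The symmetric statement holds if we fix the length of the right side. Modulo scaling, these two laws are weightings of one law by side lengths raised to the power $4/\gamma^2-1\to0$. So the law of the pair of rescaled chains approaches that of two independent $\gamma$-chains in total variation.

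For (b), take $W_1=2$ and $W_2=1$. Under $\mathsf B_3^\gamma$, the length $s$ of the curve has density proportional to $(1+s)^{-1-4/\gamma^2}s^{-2/\gamma^2}$. Given $s$, the pieces are a rooted quantum disk of boundary length $1+s$ and an independent $\gamma$-chain rescaled by $s$.

By Step~1, in both cases the pieces and their boundary measures converge in law to the surfaces in the statement, with their critical boundary measures.

\smallskip
\noindent\textbf{Step 4: Identifying the limits.}
Pass to a subsequence and a coupling in which the objects of Steps~1--3 all converge almost surely. The limit contains a critical disk and an independent curve. Embed each piece by its two marked points and the quantum midpoint of its side on the boundary of the whole disk. These points converge. By Step~2, the embedded fields converge to the fields of the pieces cut out by the limiting curve.

A bead of fixed rank has positive limiting outer length, so it converges to a bead of the limiting curve. Conversely, every bead of the limiting curve has positive outer length, so its approximations have bounded rank by Step~1. Thus the limits in Step~3 are exactly the pieces cut out by the limiting curve.

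For $\gamma<2$, the boundary measures from the two sides agree on the curve. The uniformizing maps converge uniformly and no length is lost in small beads, so they agree in the limit. The remaining properties are inherited from the boundary measures of the pieces.
\end{proof}

\section{Locality of the quantum boundary length}\label{app-local}

The conformal map onto a pocket is determined by $G$. So the usual coordinate change rule for multiplicative chaos, which concerns maps independent of the field, does not apply. We instead express $\fm$ through the flat area measure.

\begin{lemma}\label{lem-local}
The limit \eqref{eq-m} exists in probability, in the vague topology on the open semicircle. It has full support and no atoms, and it depends only on the surface $\cS$. For each pocket $\cS_\bu$, the quantum boundary length of $\cS_\bu$ is the restriction of $\fm$ to $R_\bu$.
\end{lemma}

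\begin{proof}
Let $v$ be the harmonic extension to $\D$ of the Gaussian field on the circle with covariance $-2\log|z-w|$. By \cite[Corollary~5.2]{js}, applied to the Poisson kernel, the analogue of \eqref{eq-m} for $e^v$ converges in probability to a multiple of critical chaos, along a sequence of radii $1-\eps_n$ with $\eps_{n+1}/\eps_n\to1$. For each polynomial $P$, the integral of $|P|^2e^v$ over the circle of radius $r$ increases with $r$. So the convergence holds for all $\eps\downarrow0$, uniformly over each range $[a\eps,a'\eps]$.

The boundary values of $2\Re G$ have covariance $-2\log|z-w|-2\log|z-\bar w|$, which is that of a free-boundary GFF on $\D_+$. On a compact subarc of the open semicircle, their law is absolutely continuous with respect to that of the boundary values of $v$, modulo constants. Boundary values away from an arc contribute to the Poisson integral a function that vanishes continuously on the arc. The convergence therefore transfers to $|F'|^2$. Integrating over the radius gives, for each closed subarc $J$ and $0<a<a'$,
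\begin{equation}\label{eq-box}
\sqrt{\log(1/\eps)}\int_{\{z/|z|\in J,\ a\eps<1-|z|<a'\eps\}}|F'(z)|^2\dd^2z\ \longrightarrow\ \log(a'/a)\,\fm(J)
\end{equation}
in probability.

A pocket is a JT disk, so it has a parametrization by $\D_+$ in which \eqref{eq-box} holds with its own measure $\fm'$. Choose a sequence $\eps\downarrow0$ along which both limits hold almost surely for all rational $J,a,a'$, and hence for all $J,a,a'$. The transition map $f$ from these coordinates to those of $\cS$ preserves flat area, and extends conformally across the open semicircle by reflection.

Suppose that $a<|f'|<(1+\delta)a$ on a closed arc $J$. For small $\eps$, the map $f$ sends the region in \eqref{eq-box} with parameters $(J,1,2)$ into the one with parameters $(J',a,2(1+\delta)a)$, where $J'$ is any arc containing $f(J)$ in its interior. Hence $\log2\cdot\fm'(J)\le\log(2+2\delta)\,\fm(f(J))$. Subdividing arcs and letting $\delta\downarrow0$ gives $f_*\fm'\le\fm$ on $R_\bu$, and the reverse inequality is symmetric. The same argument shows that $\fm$ does not depend on the parametrization of $\cS$.
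\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ads} E.~A\"id\'ekon and W.~Da~Silva. Growth-fragmentation process embedded in a planar Brownian excursion. \emph{Probab. Theory Related Fields} 183, 2022.

\bibitem{adh} E.~A\"id\'ekon, W.~Da~Silva and X.~Hu. The scaling limit of the volume of loop-$O(n)$ quadrangulations. Preprint, 2024.

\bibitem{abm} G.~Alsmeyer, J.~D. Biggins and M.~Meiners. The functional equation of the smoothing transform. \emph{Ann. Probab.} 40, 2012.

\bibitem{ang} M.~Ang. JT gravity as a conformal scaling limit of random flat combinatorial disks. arXiv:2610.40645.

\bibitem{ag} M.~Ang and E.~Gwynne. Critical Liouville quantum gravity and CLE$_4$. arXiv:2308.11835.

\bibitem{ahs} M.~Ang, N.~Holden and X.~Sun. Conformal welding of quantum disks. \emph{Electron. J. Probab.} 28, 2023.

\bibitem{ahps} J.~Aru, N.~Holden, E.~Powell and X.~Sun. Brownian half-plane excursion and critical Liouville quantum gravity. \emph{J. Lond. Math. Soc.} 107, 2023.

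\bibitem{app} J.~Aru, L.~Papon and E.~Powell. Thick points of the planar GFF are totally disconnected for all $\gamma\ne0$. \emph{Electron. J. Probab.} 28, 2023.

\bibitem{aps} J.~Aru, E.~Powell and A.~Sep\'ulveda. Critical Liouville measure as a limit of subcritical measures. \emph{Electron. Commun. Probab.} 24, 2019.

\bibitem{as} J.~Aru and A.~Sep\'ulveda. Two-valued local sets of the 2D continuum Gaussian free field: connectivity, labels, and induced metrics. \emph{Electron. J. Probab.} 23, 2018.

\bibitem{asw} J.~Aru, A.~Sep\'ulveda and W.~Werner. On bounded-type thin local sets of the two-dimensional Gaussian free field. \emph{J. Inst. Math. Jussieu} 18, 2019.

\bibitem{bertoin} J.~Bertoin. \emph{L\'evy processes}. Cambridge University Press, 1996.

\bibitem{budd} T.~Budd. Discrete flat disks: rigid quadrangulations. arXiv:2509.24785.

\bibitem{ct} J.~W. Cannon and W.~P. Thurston. Group invariant Peano curves. \emph{Geom. Topol.} 11, 2007.

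\bibitem{chaumont} L.~Chaumont. Excursion normalis\'ee, m\'eandre et pont pour les processus de L\'evy stables. \emph{Bull. Sci. Math.} 121, 1997.

\bibitem{ccm} L.~Chen, N.~Curien and P.~Maillard. The perimeter cascade in critical Boltzmann quadrangulations decorated by an $O(n)$ loop model. \emph{Ann. Inst. Henri Poincar\'e D} 7, 2020.

\bibitem{dms} B.~Duplantier, J.~Miller and S.~Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427, 2021.

\bibitem{ferrari-jt} F.~Ferrari. Jackiw--Teitelboim gravity, random disks of constant curvature, self-overlapping curves and Liouville CFT$_1$. arXiv:2402.08052.

\bibitem{ferrari-lattice} F.~Ferrari. Random disks of constant curvature: the lattice story. arXiv:2406.06875.

\bibitem{hp} N.~Holden and E.~Powell. Conformal welding for critical Liouville quantum gravity. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.

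\bibitem{js} J.~Junnila and E.~Saksman. Uniqueness of critical Gaussian chaos. \emph{Electron. J. Probab.} 22, 2017.

\bibitem{kammerer} E.~Kammerer. Distances on the CLE$_4$, critical Liouville quantum gravity and $3/2$-stable maps. Preprint, 2023.

\bibitem{kms} K.~Kavvadias, J.~Miller and L.~Schoug. Conformal removability of SLE$_4$. arXiv:2209.10532.

\bibitem{ks} A.~Kemppainen and S.~Smirnov. Random curves, scaling limits and Loewner evolutions. \emph{Ann. Probab.} 45, 2017.

\bibitem{msw-perc} J.~Miller, S.~Sheffield and W.~Werner. CLE percolations. \emph{Forum Math. Pi} 5, 2017.

\bibitem{msw-lqg} J.~Miller, S.~Sheffield and W.~Werner. Non-simple conformal loop ensembles on Liouville quantum gravity and the law of CLE percolation interfaces. \emph{Probab. Theory Related Fields} 181, 2021.

\bibitem{pommerenke} C.~Pommerenke. \emph{Boundary behaviour of conformal maps}. Springer, 1992.

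\bibitem{pw} E.~Powell and H.~Wu. Level lines of the Gaussian free field with general boundary data. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53, 2017.

\bibitem{remy} G.~Remy. The Fyodorov--Bouchaud formula and Liouville conformal field theory. \emph{Duke Math. J.} 169, 2020.

\bibitem{ss} O.~Schramm and S.~Sheffield. A contour line of the continuum Gaussian free field. \emph{Probab. Theory Related Fields} 157, 2013.

\bibitem{tw} S.~J. Taylor and J.~G. Wendel. The exact Hausdorff measure of the zero set of a stable process. \emph{Z. Wahrscheinlichkeitstheorie verw. Gebiete} 6, 1966.

\bibitem{vihko} S.~Vihko. Reconstruction of log-correlated fields from multiplicative chaos measures. arXiv:2408.17219.

\bibitem{ww} M.~Wang and H.~Wu. Level lines of Gaussian free field I: zero-boundary GFF. \emph{Stochastic Process. Appl.} 127, 2017.

\end{thebibliography}

\end{document}
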